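\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[KP-I with Quasi-Periodic Data]{Global Solutions of the KP-I Equation with Large Quasi-Periodic Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
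We study the KP-I equation
$$
\partial_x(\partial_t u+\partial_x^3u+6u\partial_xu)=3\partial_y^2u
$$
with smooth real initial data that are quasi-periodic in both space variables. Under a Diophantine condition on the frequencies, we prove that the problem is globally well-posed. The data may be arbitrarily large, and nothing is assumed about their spectrum. The solution stays quasi-periodic with the same frequencies. It is given at all times by a Fredholm determinant built from the initial data, which we show to be strictly positive.
\end{abstract}

\maketitle

\section{The Main Results}

The Kadomtsev--Petviashvili equation
\begin{equation}\label{kp}
\partial_x(\partial_t u+\partial_x^3u+6u\partial_xu)=3\partial_y^2u
\end{equation}
was proposed in 1970 \cite{KP} as a model for long waves with weak transverse variation. With this sign on the right-hand side it is called KP-I. Dryuma \cite{Dr} and Zakharov and Shabat \cite{ZS} found a Lax representation for it, based on the non-stationary Schr\"odinger operator
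\begin{equation}\label{lax}
i\partial_y+\partial_x^2+u .
\end{equation}
For decaying data this led to the inverse scattering theory of Manakov \cite{Ma}, Fokas and Ablowitz \cite{FA}, and Zhou \cite{Zh}. Krichever constructed the finite-gap solutions \cite{Kr1}, which are quasi-periodic but very special, and developed a spectral theory of periodic Lax operators for the KP equations \cite{Kr2}.

The Cauchy problem has also been studied by PDE methods. Molinet, Saut and Tzvetkov showed that it cannot be solved by Picard iteration in Sobolev spaces \cite{MST1}, and obtained global solutions on $\R^2$ by other means \cite{MST2}. Ionescu, Kenig and Tataru reached the energy space \cite{IKT}. Global well-posedness on the torus and the cylinder is due to Ionescu and Kenig \cite{IK}; see \cite{Ro} and the recent preprint \cite{T2} for the energy space. Localized perturbations of certain traveling waves are treated in \cite{MST3}. These PDE results rely on energies given by integrals over the plane or over a period cell.

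No such integral controls a superposition of three plane waves like
\begin{equation}\label{example}
u_0(x,y)=A_1\cos x+A_2\cos(\sqrt2\,x+y)+A_3\cos(\sqrt3\,x+\sqrt5\,y),
\end{equation}
which neither decays nor has a period. The usual conserved quantities become spatial averages, and averages do not give the pointwise bounds needed to continue a solution. For the KdV equation, the Cauchy problem with almost periodic data appears in Deift's list of open problems \cite{De}. Global existence in one space dimension is now well understood. Kotani \cite{Ko} solved KdV for smooth almost periodic data. Smooth bounded data have since been treated for KdV \cite{KdV}, for the cubic Schr\"odinger equation \cite{KWXZ}, and for the Benjamin--Ono equation \cite{BO}. For KP-I we know of no global result for general quasi-periodic data, even small analytic ones. The operator \eqref{lax} has no Weyl functions, and the group velocity of \eqref{kp} is unbounded at low as well as at high frequencies.

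We consider initial data of the form
$$
u_0(x,y)=U_0(x\omega+y\sigma),\qquad U_0:\T^\nu=(\R/2\pi\Z)^\nu\to\R,\qquad \omega,\sigma\in\R^\nu .
$$
For $n\in\Z^\nu$ put $\omega_n=n\cdot\omega$ and $\sigma_n=n\cdot\sigma$. \emph{Throughout the paper we assume that there are $\gamma,\mu>0$ such that every $n\ne0$ obeys}
\begin{equation}\label{dio}
|\omega_n|\ge\gamma|n|^{-\mu},\qquad\text{or}\qquad \omega_n=0\ \text{ and }\ |\sigma_n|\ge\gamma|n|^{-\mu}.
\end{equation}
This holds for almost every $\omega$, whatever $\sigma$ is. It also holds for \eqref{example}, and for data periodic in $x$ and $y$.

On $\T^\nu$ we write $\partial_x=\omega\cdot\nabla$ and $\partial_y=\sigma\cdot\nabla$. Let $\Pi$ be the projection onto the Fourier modes with $\omega_n=0$, and let $Q=1-\Pi$. For continuous $f$,
\begin{equation}\label{avg}
\Pi f(\theta)=\lim_{\ell\to\pm\infty}\frac1\ell\int_0^\ell f(\theta+s\omega)\,ds .
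\end{equation}
Equation \eqref{kp} forces $\partial_y^2\Pi U=0$, so $\Pi U_0$ has to be constant. The symmetry $u\mapsto c+u(t,x-6ct,y)$ removes this constant. We therefore work in the Fr\'echet space
$$
\cX=\{U\in C^\infty(\T^\nu,\R):\Pi U=0\},
$$
on which $\partial_x^{-1}$ is continuous by \eqref{dio}. There \eqref{kp} reads
\begin{equation}\label{kpt}
\partial_tU=X(U):=-\partial_x^3U-6U\partial_xU+3\partial_x^{-1}\partial_y^2U .
\end{equation}

\begin{thma}
Assume \eqref{dio}. For every $U_0\in\cX$, equation \eqref{kpt} has a solution $U\in C^\infty(\R,\cX)$ with $U(0)=U_0$. In particular, $u(t,x,y)=U(t,x\omega+y\sigma)$ is a global smooth solution of \eqref{kp}. The map $(t,U_0)\mapsto U(t)$ is continuous from $\R\times\cX$ to $\cX$.

Furthermore, let $I\ni0$ be an interval, and let $V\in C(I,C^1(\T^\nu,\R))$ with $\Pi V=0$ solve \eqref{kpt} in the sense of distributions. If $V(0)=U_0$, then $V=U$ on $I$.
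\end{thma}

Thus \eqref{example} has a global solution for all real $A_1,A_2,A_3$. We do not obtain it by continuing a local solution. It comes from a formula valid for all times. For $\lambda\ge2$ let
$$
\Omega_\lambda=\{z\in\C:\ |\im z|\,(1+(\re z)^2)>\lambda\}.
$$
This set has two components, and $e^{4itz^3}$ is bounded on the thin region between them.

\begin{thmb}
Assume \eqref{dio} and let $U_0\in\cX$. There are $\lambda\ge2$ and a holomorphic function $a:\Omega_{2\lambda}\times\Omega_{2\lambda}\to C^\infty(\T^\nu)$, constructed from $U_0$ in Lemma~\ref{lem:kernel}, with the following property. Let $\Gamma$ be the positively oriented boundary of $\Omega_{3\lambda}$, and set
$$
K_t(z,z')=\frac1{(2\pi i)^2}\int_\Gamma a(z,w)\,\frac{e^{4it(w^3-z'^3)}-1}{w-z'}\,dw,\qquad z,z'\in\Gamma .
$$
For every $t\in\R$, the Fredholm series of $\det(1+K_t)$ converges in $C^\infty(\T^\nu)$ to a strictly positive function, and the solution in Theorem~A is
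$$
U(t)=U_0+2\partial_x^2\log\det(1+K_t).
$$
\end{thmb}

\begin{remark}
$(1)$ The determinant is a tau function in the sense of Sato and of Segal and Wilson \cite{SW}. The closest earlier work is \cite{Ko}. From it we take the use of a contour that approaches the spectrum at infinity, and the idea of reducing the non-vanishing of the tau function to rational multipliers. There the input consists of Weyl functions, and positivity comes from their Herglotz property. Both have to be replaced here.

$(2)$ Several other ingredients are known. The Riccati equation \eqref{ric} is a form of the Miura map for KP; compare \cite{KM}. The kernel $\chi$ below is a Cauchy--Baker--Akhiezer kernel \cite{GO}. Lemma~\ref{lem:darboux} is the binary Darboux transformation \cite{MS}. The approximation of the equation by flows at a large spectral parameter follows an idea of Killip and Vi\c san \cite{KV}. We prove all the statements we use.

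$(3)$ We make no claim about frequencies that violate \eqref{dio}, or about boundedness or almost periodicity as $t\to\infty$.
\end{remark}

The proof is organized as follows. Section~\ref{sec2} begins with the construction of Bloch solutions of \eqref{lax} for all $z\in\Omega_\lambda$. Near the boundary of $\Omega_\lambda$ perturbation theory in $1/z$ does not suffice. We use instead that the linearized Riccati equation is self-adjoint up to an error of size $|z|^{-2}$, which is exactly the width allowed by $e^{4itz^3}$. We then estimate the kernel $a$ and define a determinant $\tau(g)$ for every multiplier $g$ that is bounded, with bounded reciprocal, on the thin region. Rational multipliers correspond to Darboux transformations. In Section~\ref{sec3} we show, by averaging along $x$-lines, that $\tau$ stays strictly positive under limits of Darboux transformations. We then verify that $g=e^{4itz^3}$ produces a solution.

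\section{Preliminary Lemmas}\label{sec2}

We write $C^\infty=C^\infty(\T^\nu,\C)$, $\langle f\rangle$ for the mean of $f$, and $\beta=\im z$. For a function $F$ of $z$ we put $F^*(z)=\overline{F(\bar z)}$. An estimate $O(\cdot)$ for a function with values in $C^\infty$ is meant in every $C^k$ norm, with a constant depending on $k$.

For $z\in\overline{\Omega_\lambda}$ we have
\begin{equation}\label{geom}
|z|\ge(\lambda/2)^{1/3}\ge1,\qquad |\beta|\ge\tfrac\lambda2|z|^{-2}\ge|z|^{-2}.
\end{equation}
Let $D(z)$ be the closed disc of radius $|z|^{-2}/10$ about such a point. By \eqref{geom}, the quantity defining $\Omega_\lambda$ differs on $D(z)$ from its value at $z$ by a factor between $0.9^3>1/2$ and $1.1^3<4/3$.

Let $u\in\cX$. The function $e^{ixz-iy(z^2+\ve)}m(\theta+x\omega+y\sigma)$ is annihilated by \eqref{lax} if
\begin{equation}\label{bloch}
(i\partial_y+\partial_x^2+2iz\partial_x+u+\ve)m=0 .
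\end{equation}
Put $m=e^\phi$ and $q=-i\partial_x\phi$. Applying $Q$ and $\Pi$, we see that \eqref{bloch} is equivalent to the two equations
\begin{align}
(2z+S)q+Q(q^2)&=u,\qquad S:=-i\partial_x+\partial_x^{-1}\partial_y,\label{ric}\\
i\partial_y\Pi\phi&=\Pi(q^2)-\ve .\label{ric2}
\end{align}
The operator $S$ has the real symbol $\omega_n+\sigma_n/\omega_n$. It is self-adjoint on $QL^2$ and, by \eqref{dio}, continuous on $QC^\infty$.

\begin{lemma}\label{lem:lin}
Let $\beta\ne0$, and let $h\in L^\infty$ obey $|\im h|\le|\beta|$. Then $A=2z+S+Qh$ has an inverse on $QL^2$ of norm at most $|\beta|^{-1}$. If in addition $h$ is smooth and $\|h\|_{C^s}\le1$ for an integer $s$, then the norm of $A^{-1}$ on $QH^s$ is at most $C_s(1+|\beta|^{-1})^{s+1}$.
\end{lemma}

\begin{proof}
The operator $2\re z+S+Q\re h$ is self-adjoint on $QL^2$. After adding $2i\beta$ it has an inverse of norm at most $(2|\beta|)^{-1}$. The remaining term $iQ\im h$ has norm at most $|\beta|$, so a Neumann series gives the first claim.

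Let $A_\alpha$ be the operator with $h(\cdot+\alpha)$ in place of $h$. Since $S$ and $Q$ commute with translations, $(A^{-1}f)(\cdot+\alpha)=A_\alpha^{-1}[f(\cdot+\alpha)]$. Differentiating this $s$ times in $\alpha$ gives the second claim.
\end{proof}

Equation \eqref{ric} has the formal solution $\sum_{j\ge1}q_jz^{-j}$, where
\begin{equation}\label{rec}
q_1=\tfrac12u,\qquad 2q_{j+1}=-Sq_j-Q\sum_{k+l=j}q_kq_l .
\end{equation}
The first coefficient is real. This is what allows us to apply Lemma~\ref{lem:lin} in all of $\Omega_\lambda$.

\begin{lemma}\label{lem:ric}
Let $\cB\subset\cX$ be bounded and let $\lambda$ be sufficiently large, depending on $\cB$. For $u\in\cB$ and $z\in\Omega_\lambda$, equation \eqref{ric} has exactly one solution $q\in QC^\infty$ with $|\im q|\le|\beta|/2$. It is holomorphic in $z$ and continuous in $u$. For every $J$,
\begin{equation}\label{asym}
q=\sum_{1\le j<J}q_jz^{-j}+O(|z|^{-J}),
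\end{equation}
uniformly in $u\in\cB$ and $z\in\Omega_\lambda$.
\end{lemma}

\begin{proof}
Let $q^J=\sum_{j\le J}q_jz^{-j}$. By \eqref{rec},
$$
e_J:=(2z+S)q^J+Q((q^J)^2)-u=O(|z|^{-J}).
$$
Fix an integer $s>\nu/2$, and put $L=2s+2$ and $J_0=2L+2$. Since $q_1$ is real,
$$
|\im q^{J_0}|\le C|\beta||z|^{-2}+C|z|^{-2}.
$$
By \eqref{geom}, for large $\lambda$ we therefore have $|\im q^{J_0}|\le|\beta|/4$, and also $\|2q^{J_0}\|_{C^s}\le1$. Lemma~\ref{lem:lin} shows that $A=2z+S+2Qq^{J_0}$ has an inverse on $QH^s$ of norm at most $C|z|^L$.

The function $q=q^{J_0}+\rho$ solves \eqref{ric} if
$$
\rho=-A^{-1}\big(e_{J_0}+Q(\rho^2)\big).
$$
On the ball $\|\rho\|_{H^s}\le|z|^{-L-1}$ the right-hand side has norm at most $C|z|^{-L-2}$ and Lipschitz constant at most $C|z|^{-1}$. For large $\lambda$ it is thus a contraction of this ball. The fixed point is a uniform limit of iterates holomorphic in $z$, and it obeys $\|\rho\|_\infty\le|\beta|/4$. Hence $|\im q|\le|\beta|/2$.

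If $u$ is replaced by $u(\cdot+\alpha)$, the fixed point becomes $\rho(\cdot+\alpha)$. By the implicit function theorem this depends smoothly on $\alpha$ in $H^s$, so $q\in C^\infty$. Differentiating \eqref{ric} by a multi-index $p\neq0$ gives
$$
(A+2Q\rho)\,\partial^pq=\partial^pu-Q\sum_{0<p'<p}\binom p{p'}\partial^{p'}q\,\partial^{p-p'}q .
$$
The operator on the left again has an inverse of norm at most $C|z|^L$ on $QH^s$. By induction, for every $k$ there are $C_k,n_k$ with
\begin{equation}\label{poly}
\|q\|_{H^k}\le C_k|z|^{n_k}.
\end{equation}
In particular, $q$ is holomorphic with values in $C^\infty$.

Suppose that $q'$ solves \eqref{ric} with $u'$ in place of $u$, and that $|\im q'|\le|\beta|/2$. Then $(2z+S+Q(q+q'))(q-q')=u-u'$, and Lemma~\ref{lem:lin} yields
\begin{equation}\label{lip}
\|q-q'\|_{L^2}\le|\beta|^{-1}\|u-u'\|_{L^2}.
\end{equation}
This proves uniqueness and, by interpolation with \eqref{poly}, continuity in $u$.

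Finally, let $J\ge J_0$. For large $|z|$ we have $|q^J-q^{J_0}|\le|\beta|/4$, so \eqref{lip} applies to $q'=q^J$ and $u'=u+e_J$. It gives $\|q-q^J\|_{L^2}\le C_J|z|^{2-J}$. For bounded $|z|$ the same bound follows from \eqref{poly}. Since $J$ is arbitrary, interpolation with \eqref{poly} gives \eqref{asym}.
\end{proof}

We now pass from $q$ to a normalized Bloch function. Part (2) of the next lemma will remove the small divisors from the kernel $a$.

\begin{lemma}\label{lem:m}
In the setting of Lemma~\ref{lem:ric}, with $\lambda$ sufficiently large, there are holomorphic functions $\ve:\Omega_\lambda\to\C$ and $m:\Omega_\lambda\to C^\infty$ that solve \eqref{bloch}, depend continuously on $u$, and have the following properties.

$(1)$ There are $m_j\in C^\infty$, with $m_0=1$, such that $m=\sum_{j<J}m_jz^{-j}+O(|z|^{-J})$ for every $J$, uniformly in $u\in\cB$ and $z\in\Omega_\lambda$.

$(2)$ Let $F_n(z,w)$ be the $n$-th Fourier coefficient of $m(z)m^*(w)-1$. Then $F_n(z,w)=0$ whenever $z,w\in\Omega_\lambda$ and $z-w+\omega_n=0$.
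\end{lemma}

\begin{proof}
Put $\ve=\langle q^2\rangle$ and $\phi=i\partial_x^{-1}q-i\partial_y^{-1}(\Pi(q^2)-\ve)$. Both inverses are continuous on the relevant subspaces of $C^\infty$ by \eqref{dio}, and \eqref{ric2} holds. Let $d(z)=\langle e^{\phi(z)+\phi^*(z)}\rangle$. Then $d^*=d$, and $|d-1|<1/2$ for large $\lambda$. The function $m=d^{-1/2}e^\phi$ solves \eqref{bloch}, and $(1)$ follows from \eqref{asym}. Moreover $\langle m(z)m^*(z)\rangle=1$, which is $(2)$ for $n=0$.

Let $n\ne0$, and put $W=\partial_xm(z)\,m^*(w)-m(z)\,\partial_xm^*(w)$. Multiply \eqref{bloch} by $m^*(w)$, multiply the conjugate equation for $m^*(w)$ by $m(z)$, and subtract. The $n$-th Fourier coefficient of the result is
$$
\big[\sigma_n+(z+w)\omega_n-\ve(z)+\ve^*(w)\big]F_n(z,w)=i(z-w+\omega_n)\widehat W(n).
$$
Set $w=z+\omega_n$. Since $\ve=O(|z|^{-2})$ and $(\omega_n,\sigma_n)\ne(0,0)$, the bracket is non-zero for large $|\im z|$. So $F_n(z,z+\omega_n)=0$ there. The set of $z$ with $z,z+\omega_n\in\Omega_\lambda$ consists of the region above one graph and the region below another. Analytic continuation in each of them gives $(2)$.
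\end{proof}

\begin{lemma}\label{lem:kernel}
The series
$$
a(z,w)=\sum_{n\in\Z^\nu}\frac{F_n(z,w)}{z-w+\omega_n}\,e^{in\cdot\theta}
$$
defines a holomorphic function $\Omega_{2\lambda}\times\Omega_{2\lambda}\to C^\infty$, and
\begin{equation}\label{abound}
a(z,w)=O(|z|^{-1}|w|^{-1})
\end{equation}
uniformly in $u\in\cB$.
\end{lemma}

\begin{proof}
Write $\ell=z-w+\omega_n$. By Lemma~\ref{lem:m}(2), $F_n/\ell$ is holomorphic on $\Omega_\lambda\times\Omega_\lambda$. It suffices to show that for every $k$,
\begin{equation}\label{claim}
|F_n/\ell|\le C_k(1+|n|)^{-k}|z|^{-1}|w|^{-1},\qquad z,w\in\Omega_{2\lambda}.
\end{equation}
Since $\overline{F_{-n}(\bar w,\bar z)}=F_n(z,w)$, we may assume $R:=|w|\ge|z|$. Fix $z$, and note that $D(w)\subset\Omega_\lambda$. If $F$ and $F/\ell$ are holomorphic on $D(w)$ in the second variable, then at the center
\begin{equation}\label{div}
|F/\ell|\le20R^2\max_{D(w)}|F| .
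\end{equation}
Indeed, either $|\ell|\ge R^{-2}/20$ at the center, or this holds on the boundary circle and the maximum principle applies.

By Lemma~\ref{lem:m}(1) and \eqref{div}, we have $|F_n/\ell|\le C_k(1+|n|)^{-k}R^2$ for every $k$. This proves \eqref{claim} when $R\le C_1(1+|n|)$, for any fixed $C_1$. We may therefore assume $|\omega_n|\le R/10$ and $R\ge20\lambda$.

If $|z-w|\ge R/4$, then $|\ell|\ge R/10$. Also $|F_n|\le C_k(1+|n|)^{-k}|z|^{-1}$, because $m_0=1$. Hence \eqref{claim} holds.

If $|z-w|<R/4$, put $w_0=z+\omega_n$, so that $|w_0|\ge R/2$. We have $w_0\in\Omega_\lambda$. This is clear if $|\beta|>\lambda$. Otherwise $|\re z|\ge0.7R$, so $|\re w_0|\ge\frac67|\re z|$, and $(\frac67)^2>\frac12$. By Lemma~\ref{lem:m}(1), for $w'\in\Omega_\lambda$ with $|w'|\ge R/2$,
$$
|F_n(z,w')-T(w')|\le C_k(1+|n|)^{-k}R^{-4},\qquad T(w')=\sum_{j=0}^3c_j\,w'^{-j},
$$
where $|c_j|\le C_k(1+|n|)^{-k}$. As $F_n(z,w_0)=0$, the number $T(w_0)$ obeys the same bound as the error. Now $\ell=w_0-w$, and
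$$
\frac{F_n}\ell=\frac{F_n-T+T(w_0)}\ell+\frac{T(w)-T(w_0)}{w_0-w}.
$$
Both terms are at most $C_k(1+|n|)^{-k}R^{-2}$, the first by \eqref{div} and the second by direct calculation. This proves \eqref{claim}.
\end{proof}

From now on we fix $u\in\cX$ and a corresponding $\lambda$, and we set
$$
\Omega=\Omega_{4\lambda},\qquad \Sigma=\C\setminus\overline\Omega,\qquad \Gamma=\partial\Omega_{3\lambda}\subset\Sigma .
$$
The following definition lists the properties of $(\ve,m,a)$ that survive Darboux transformations.

\begin{defi}
A Bloch family for $v\in\cX$ consists of holomorphic functions $\ve:\Omega\to\C$, $m:\Omega\to C^\infty$ and $a:\Omega\times\Omega\to C^\infty$ such that:
\begin{itemize}
\item[(B1)] equation \eqref{bloch} holds with $v$ in place of $u$;
\item[(B2)] $\chi(z,w):=(z-w)^{-1}+a(z,w)$ obeys $(z-w-i\partial_x)\chi=m(z)m^*(w)$;
\item[(B3)] $m(z)\to1$ in $C^\infty$ as $|\im z|\to\infty$.
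\end{itemize}
\end{defi}

Lemmas~\ref{lem:m} and \ref{lem:kernel} provide a Bloch family for $u$. We record some properties of an arbitrary Bloch family. The operator $z-w-i\partial_x$ has an inverse of norm at most $|\im(z-w)|^{-1}$ on every $H^k$. Therefore (B2) and (B3) imply
\begin{equation}\label{sym}
\overline{\chi(\bar w,\bar z)}=-\chi(z,w),\qquad \lim_{|\im z|\to\infty}\chi(z,w)=0 .
\end{equation}
On the diagonal, (B2) gives
\begin{equation}\label{diag}
P(z):=m(z)m^*(z)=1-i\partial_xa(z,z),\qquad\text{hence}\qquad\Pi P(z)=1 .
\end{equation}

\begin{lemma}\label{lem:pos}
$(1)$ Let $\beta\ne0$ and $N\in C^\infty$. If $N-(2\beta)^{-1}\partial_xN\ge0$ and $\Pi N>0$ everywhere, then $N>0$ everywhere.

$(2)$ For a Bloch family and $z\in\Omega$, the function $N(z)=(z-\bar z)\chi(z,\bar z)$ obeys
\begin{equation}\label{Npos}
N(z)-(2\beta)^{-1}\partial_xN(z)\ge0,\qquad \Pi N(z)\cdot\Pi N(\bar z)\ge1 .
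\end{equation}
In particular, $N(z)>0$.
\end{lemma}

\begin{proof}
$(1)$ With $h=N-(2\beta)^{-1}\partial_xN$ we have
$$
N(\theta)=\int_0^\infty e^{-s}\,h\Big(\theta+\frac{s\omega}{2\beta}\Big)\,ds\ge0 .
$$
If $N(\theta)=0$, then $h$ vanishes on a half-line. By \eqref{avg} this gives $\Pi N(\theta)=\Pi h(\theta)=0$, a contradiction.

$(2)$ By (B2), $N(z)-(2\beta)^{-1}\partial_xN(z)=|m(z)|^2$. So $\Pi N(z)=\Pi|m(z)|^2$. By \eqref{avg}, the Cauchy--Schwarz inequality and \eqref{diag},
$$
\Pi|m(z)|^2\cdot\Pi|m(\bar z)|^2\ge|\Pi P(z)|^2=1 .
$$
Now apply $(1)$.
\end{proof}

For $\zeta\in\Omega$ let $b_\zeta(z)=(z-\zeta)/(z-\bar\zeta)$.

\begin{lemma}\label{lem:darboux}
Let $(\ve,m,a)$ be a Bloch family for $v$, and let $\zeta\in\Omega$. Then $\ve$ together with
\begin{align*}
\tilde m(z)&=\frac1{b_\zeta(z)}\Big[m(z)-\frac{\chi(z,\bar\zeta)}{\chi(\zeta,\bar\zeta)}\,m(\zeta)\Big],\\
\tilde\chi(z,w)&=\frac{b_\zeta(w)}{b_\zeta(z)}\Big[\chi(z,w)-\frac{\chi(z,\bar\zeta)\chi(\zeta,w)}{\chi(\zeta,\bar\zeta)}\Big]
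\end{align*}
defines a Bloch family for $\tilde v=v+2\partial_x^2\log N(\zeta)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pos}, $\chi(\zeta,\bar\zeta)$ has no zeros and $\tilde v\in\cX$. The brackets vanish at $z=\zeta$ and have at most simple poles at $z=\bar\zeta$. The second bracket also vanishes at $w=\bar\zeta$ and has at most a simple pole at $w=\zeta$. Hence $\tilde m$ and $(z-w)\tilde\chi$ are holomorphic. The latter equals $1$ for $z=w$, so $\tilde\chi-(z-w)^{-1}$ is holomorphic too. Property (B3) follows from \eqref{sym}.

It suffices to check (B1) and (B2) for generic $z,w$. Fix $\theta$ and evaluate all functions at $\theta+x\omega+y\sigma$. Put
$$
E(z)=e^{ixz-iy(z^2+\ve(z))},\qquad\psi(z)=E(z)m(z),\qquad\Phi(z,w)=-iE(z)E^*(w)\chi(z,w).
$$
Then $(i\partial_y+\partial_x^2+v)\psi=0$. With $\psi=\psi(z)$ and $\psi^*=\psi^*(w)$, we have
\begin{equation}\label{Phi}
\Phi_x=\psi\psi^*,\qquad \Phi_y=i(\psi_x\psi^*-\psi\psi^*_x).
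\end{equation}
The first identity is (B2). The two sides of the second have the same $x$-derivative, by the equations for $\psi$ and $\psi^*$. Their difference is therefore $E(z)E^*(w)$ times a function on $\T^\nu$ annihilated by $z-w-i\partial_x$. It vanishes for $\im z\ne\im w$, and then everywhere by continuity.

Write $\psi_1=\psi(\zeta)$, $\psi_1^*=\psi^*(\bar\zeta)$, $F=\Phi(\zeta,\bar\zeta)$, $G=\Phi(z,\bar\zeta)$ and $H=\Phi(\zeta,w)$. Then $\tilde v=v+2(F_x/F)_x$. By \eqref{sym}, the functions corresponding to $\psi$, $\psi^*$ and $\Phi$ for the new family are
$$
\frac1{b_\zeta(z)}\Big(\psi-\frac{\psi_1G}F\Big),\qquad b_\zeta(w)\Big(\psi^*-\frac{\psi_1^*H}F\Big),\qquad\frac{b_\zeta(w)}{b_\zeta(z)}\Big(\Phi-\frac{GH}F\Big).
$$
By \eqref{Phi}, the $x$-derivative of the third is the product of the first two. This is (B2).

Let $\mathcal L=i\partial_y+\partial_x^2+\tilde v$. From \eqref{Phi},
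$$
iF_y=F_{xx}-2\psi_{1,x}\psi_1^*,\qquad iG_y+G_{xx}=2\psi\,\psi^*_{1,x}.
$$
The first identity gives $\mathcal L(\psi_1/F)=0$. The second then gives
$$
\mathcal L(\psi_1G/F)=2\psi\,(\psi_1\psi_1^*/F)_x=(\tilde v-v)\psi=\mathcal L\psi ,
$$
which is (B1).
\end{proof}

The KP-I vector field appears in the expansion of $P$. We need this expansion with constants that depend only on the potential, and not on the Bloch family.

\begin{lemma}\label{lem:P}
Let $\cB'\subset\cX$ be bounded. There is $\Lambda$ such that for every $v\in\cB'$, every Bloch family for $v$, and $|\im z|\ge\Lambda$,
$$
\partial_xP(z)=-\frac{v_x}{2z^2}+\frac{v_y}{2z^3}-\frac{X(v)}{8z^4}+O(|z|^{-5}).
$$
The constants depend only on $\cB'$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:ric} to $\cB'$. It gives a number $\lambda'$ and, for $v\in\cB'$, a solution $q$ on $\Omega_{\lambda'}$. By (B3), when $|\im z|$ is large enough the function $-i\partial_x\log m$ is defined, is bounded by $1$, and solves \eqref{ric} with right-hand side $v$. By uniqueness it equals $q$. By analytic continuation, $\partial_xm=iqm$ holds in both half-planes $|\im z|>\max(4\lambda,\lambda')$. There
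$$
\partial_xP=i(q-q^*)P .
$$
Let $\varphi=i\partial_x^{-1}(q-q^*)$. Then $Pe^{-\varphi}$ is annihilated by $\partial_x$, so $\Pi P=1$ implies $P=e^\varphi/\Pi(e^\varphi)$.

The recursion \eqref{rec} gives
$$
q_2=-\frac{Sv}4,\qquad q_3=\frac{S^2v-Q(v^2)}8,\qquad q_4=\frac{-S^3v+SQ(v^2)+2Q(vSv)}{16}.
$$
The operator $\partial_x^{-1}\partial_y$ preserves real functions. Taking imaginary parts and using \eqref{asym}, we find
$$
i(q-q^*)=-\frac{v_x}{2z^2}+\frac{v_y}{2z^3}+\frac{v_{xxx}+4vv_x-3\partial_x^{-1}v_{yy}}{8z^4}+O(|z|^{-5}).
$$
Hence $P=1-v/(2z^2)+O(|z|^{-3})$ for $|\im z|\ge\Lambda$, with $\Lambda$ large. Multiplying the two expansions proves the lemma.
\end{proof}

We turn to the determinant. In what follows, $a$ and $\chi$ refer to the Bloch family of $u$ from Lemma~\ref{lem:kernel}. Let $\cH$ be the group of holomorphic functions $g$ on $\Sigma$ with
$$
\|g\|:=\sup_\Sigma\max(|g|,|g|^{-1})<\infty .
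$$
We write $g_j\to g$ if $g_j$ converges to $g$ pointwise and $\sup_j\|g_j\|<\infty$. For $g\in\cH$ define
\begin{gather*}
M_g(w,z)=\frac{g(w)/g(z)-1}{w-z},\qquad K_g(z,z')=\frac1{(2\pi i)^2}\int_\Gamma a(z,w)M_g(w,z')\,dw,\\
\tau(g)=\sum_{p\ge0}\frac1{p!}\int_{\Gamma^p}\det\big[K_g(z_i,z_j)\big]_{i,j=1}^p\,dz_1\cdots dz_p .
\end{gather*}
Note that $\tau(1)=1$, and that $\tau(cg)=\tau(g)$ for constants $c\ne0$.

\begin{lemma}\label{lem:tau}
$(1)$ The series converges in $C^\infty$. The set $\{\tau(g):\|g\|\le B\}$ is bounded in $C^\infty$ for each $B$, and $g_j\to g$ implies $\tau(g_j)\to\tau(g)$ in $C^\infty$.

$(2)$ Let $f$ be bounded and holomorphic on $\Sigma$. Then $s\mapsto\tau(ge^{sf})$ is entire. Its derivative $\dot\tau(g;f)$ at $s=0$ is linear in $f$, is continuous in $g$ in the sense of $(1)$, and equals the derivative of $\tau(g(1+sf))$ at $s=0$.
\end{lemma}

\begin{proof}
For $z\in\Gamma$ the disc $D(z)$ lies in $\Sigma$. Using the maximum principle when $w\in D(z)$, we get
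$$
|M_g(w,z)|\le\frac{C\|g\|^2}{|w-z|+|z|^{-2}},\qquad w,z\in\Gamma .
$$
Since $\Gamma$ consists of two Lipschitz graphs,
$$
\int_\Gamma\frac{|dw|}{|w|\,(|w-z|+|z|^{-2})}\le\frac{C\log(2+|z|)}{|z|}\le C|z|^{-1/2}.
$$
With \eqref{abound} this gives $\|K_g(z,z')\|_{C^k}\le C_k\|g\|^2|z|^{-1}|z'|^{-1/2}$.

A derivative of order $k$ of the $p\times p$ determinant is a sum of $p^k$ determinants. By Hadamard's inequality, each is bounded by
$$
p^{p/2}(C_k\|g\|^2)^p\prod_j|z_j|^{-3/2}.
$$
This is integrable on $\Gamma^p$, and the integrals are summable after multiplication by $p^k/p!$. Part $(1)$ follows by dominated convergence.

The bounds are locally uniform in $s$. So the series for $\tau(ge^{sf})$, and for $\tau(g(1+sf))$ with small $s$, are holomorphic in $s$ and may be differentiated termwise. In both cases
$$
\partial_sM(w,z)\big|_{s=0}=\frac{g(w)}{g(z)}\,\frac{f(w)-f(z)}{w-z},
$$
which is linear in $f$. Continuity of $\dot\tau$ in $g$ follows from $(1)$ and Cauchy's formula.
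\end{proof}

\begin{lemma}\label{lem:finite}
Let $z_1,\dots,z_p,w_1,\dots,w_p\in\Omega$ be distinct, and let $r(z)=\prod_j(z-z_j)/(z-w_j)$. Then
$$
\tau(r)=\frac{\det[\chi(z_i,w_j)]}{\det[(z_i-w_j)^{-1}]}.
$$
\end{lemma}

\begin{proof}
The function $M_r(w,z)\prod_j(w-w_j)(z-z_j)$ is a polynomial of degree less than $p$ in each variable. Hence
$$
M_r(w,z)=\sum_{j,k}\frac{B_{jk}}{(w-w_j)(z-z_k)}
$$
for some matrix $B$. Since $M_r(z_i,z)=(z-z_i)^{-1}$, the matrix $B$ is the inverse of $[(z_i-w_j)^{-1}]$. By \eqref{abound}, Cauchy's formula on $\Omega_{3\lambda}$ applies to $a$ in each variable. It gives
$$
K_r(z,z')=\frac1{2\pi i}\sum_{j,k}\frac{a(z,w_j)B_{jk}}{z'-z_k}.
$$
The Fredholm determinant of this finite rank kernel is $\det(1+[a(z_i,w_j)]B)$, by Cauchy's formula again. This is the stated quotient.
\end{proof}

Let $\cR$ be the set of functions $c\,b_{\zeta_1}\cdots b_{\zeta_p}$, where $|c|=1$, $p\ge0$, and the $2p$ points $\zeta_j,\bar\zeta_j\in\Omega$ are distinct. Whenever $\tau(g)>0$ we put
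$$
u_g=u+2\partial_x^2\log\tau(g)\in\cX .
$$

\begin{corollary}\label{cor:rat}
Let $r\in\cR$. Then $\tau(r)>0$, and there is a Bloch family $(\ve,m_r,a_r)$ for $u_r$ such that
\begin{equation}\label{cocycle}
\tau\Big(r\cdot\frac{\,\cdot-z\,}{\,\cdot-w\,}\Big)=\tau(r)\big(1+(z-w)a_r(z,w)\big),\qquad z,w\in\Omega .
\end{equation}
\end{corollary}

\begin{proof}
For any Bloch family let $\Delta$ denote the quotient of determinants in Lemma~\ref{lem:finite}. Suppose $(z_1,w_1)=(\zeta,\bar\zeta)$, and let $\tilde\chi$ be as in Lemma~\ref{lem:darboux}. Taking a Schur complement, we find
$$
\det[\chi(z_i,w_j)]_{i,j\ge1}=\chi(\zeta,\bar\zeta)\prod_{j\ge2}\frac{b_\zeta(z_j)}{b_\zeta(w_j)}\,\det[\tilde\chi(z_i,w_j)]_{i,j\ge2}.
$$
The kernel $(z-w)^{-1}$ is left unchanged by $\chi\mapsto\tilde\chi$, and it obeys the same identity. Thus $\Delta=N(\zeta)\tilde\Delta$, where $\tilde\Delta$ is formed from $\tilde\chi$ and the remaining points.

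Now apply Lemma~\ref{lem:darboux} successively with $\zeta_1,\dots,\zeta_p$. By Lemma~\ref{lem:finite}, $\tau(r)$ is the product of the $p$ positive functions $N$ that occur. So the final potential is $u_r$. The same calculation with one more pair $(z,w)$ gives \eqref{cocycle} when all points are distinct. The general case follows by continuity.
\end{proof}

\section{Proof of the Main Results}\label{sec3}

Let $\cG$ be the set of all $g\in\cH$ with $r_j\to g$ for some sequence $r_j\in\cR$. A slight motion of $\zeta$ changes $b_\zeta^{\pm1}$ only slightly, uniformly on $\Sigma$. Hence every finite product of factors $b_\zeta$ is a uniform limit of elements of $\cR$. Since $b_\zeta^{-1}=b_{\bar\zeta}$, it follows that $\cG$ is a group containing all these products.

By Corollary~\ref{cor:rat} and Lemma~\ref{lem:tau}, $\tau\ge0$ on $\cG$. Global existence depends on the strict inequality.

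\begin{lemma}\label{lem:strict}
For every $g\in\cG$ we have $\tau(g)>0$ on $\T^\nu$.
\end{lemma}

\begin{proof}
We first show that if $g\in\cG$ and $\tau(g)>0$, then $\tau(gb_\zeta)>0$ for every $\zeta\in\Omega$. Let $r_j\to g$ with $r_j\in\cR$. By \eqref{cocycle}, the quotients $\tau(r_jb_\zeta^{\pm1})/\tau(r_j)$ are the functions $N(\zeta)$ and $N(\bar\zeta)$ of a Bloch family. They therefore obey \eqref{Npos}. They converge in $C^\infty$ to $N^\pm=\tau(gb_\zeta^{\pm1})/\tau(g)\ge0$, and so
$$
N^+-(2\im\zeta)^{-1}\partial_xN^+\ge0,\qquad\Pi N^+\cdot\Pi N^-\ge1 .
$$
Thus $\Pi N^+>0$ everywhere, and Lemma~\ref{lem:pos}(1) gives $N^+>0$.

Now let $g\in\cG$ be arbitrary, and let $r_j\to g$ with $r_j\in\cR$. Then $g/r_j\in\cG$ and $g/r_j\to1$. Hence $\tau(g/r_j)$ is real and tends to $1$ uniformly. Fix $j$ with $\tau(g/r_j)>0$, and multiply by the finitely many factors of $r_j$, one at a time.
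\end{proof}

We will approximate $f_\infty(z)=4z^3$ by the functions
\begin{equation}\label{fk}
f_\kappa(z)=\frac{4z^3}{1+z^4/\kappa^4}=\kappa^4\sum_{j=1}^4\frac1{z-\zeta_j},\qquad\zeta_j=\kappa e^{i\pi(2j-1)/4}.
\end{equation}
For $80\lambda\le\kappa<\infty$ the poles lie in $\Omega$, and $f_\kappa$ is bounded on $\Sigma$. Put $g_{t,\kappa}=e^{itf_\kappa}$.

\begin{lemma}\label{lem:approx}
For every $T>0$ there is $B$ with the following property. If $|t|\le T$ and $80\lambda\le\kappa\le\infty$, then $g_{t,\kappa}$ is the limit of a sequence $r_j\in\cR$ with $\|r_j\|\le B$. In particular, $g_{t,\kappa}\in\cG$ and $\|g_{t,\kappa}\|\le B$.
\end{lemma}

\begin{proof}
Let $z\in\overline\Sigma$, so that $|\im z|\le4\lambda$. Either $|z|\le\kappa/2$, or $|z|\ge40\lambda$ and $\re z^4>0$. In both cases
$$
|1+z^4/\kappa^4|\ge\tfrac12\max(1,|z|^4/\kappa^4).
$$
Hence $|f_\kappa'(z)|\le C|z|^2$ with an absolute constant $C$. Integrating vertically from the real axis, we get $|\im(tf_\kappa)|\le M$ on $\overline\Sigma$, with $M=CT\lambda^3$.

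For integers $j\ge M$ consider the rational function
$$
\Big(\frac{1+itf_\kappa/(2j)}{1-itf_\kappa/(2j)}\Big)^j .
$$
It has modulus $1$ on $\R$ and modulus between $e^{-2M}$ and $e^{2M}$ on $\overline\Sigma$. It is therefore a unimodular constant times a finite product of factors $b_\zeta$ with $\zeta\in\Omega$. As $j\to\infty$ it converges pointwise to $g_{t,\kappa}$. After a slight motion of the zeros we obtain the claim, with $B=2e^{2M}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $u=U_0$ above. For $g=g_{t,\infty}$, the kernel $K_g$ is the kernel $K_t$ of the theorem. Convergence and positivity of the determinant follow from Lemmas~\ref{lem:tau}, \ref{lem:strict} and \ref{lem:approx}. Put
$$
U_\kappa(t)=u_{g_{t,\kappa}},\qquad U=U_\infty .
$$
We must show that $U$ solves \eqref{kpt}. That it is the only solution is shown in the proof of Theorem~A.

Fix $T$, and let $B$ be as in Lemma~\ref{lem:approx}. By Lemma~\ref{lem:tau}, $(t,\kappa)\mapsto\tau(g_{t,\kappa})$ is continuous from the compact set $[-T,T]\times[80\lambda,\infty]$ to $C^\infty$. By Lemma~\ref{lem:strict}, there is $\delta>0$ with $\tau(g_{t,\kappa})\ge2\delta$ on this set. Consequently
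\begin{equation}\label{conv}
U_\kappa\to U\quad\text{in }C([-T,T],\cX)\quad\text{as }\kappa\to\infty .
\end{equation}

For finite $\kappa$ and $g\in\cG$ define
$$
X_\kappa(g)=2\partial_x^2\,\frac{\dot\tau(g;if_\kappa)}{\tau(g)} .
$$
By Lemma~\ref{lem:tau}(2), $\partial_tU_\kappa(t)=X_\kappa(g_{t,\kappa})$. We first compute $X_\kappa(r)$ for $r\in\cR$. Take $z=\zeta-s$ and $w=\zeta$ in \eqref{cocycle}, and differentiate at $s=0$. This gives
$$
\dot\tau\big(r;(\cdot-\zeta)^{-1}\big)=-\tau(r)\,a_r(\zeta,\zeta).
$$
Let $P_r=m_rm_r^*$. By \eqref{fk} and \eqref{diag},
$$
X_\kappa(r)=-2i\kappa^4\sum_{j=1}^4\partial_x^2a_r(\zeta_j,\zeta_j)=2\kappa^4\sum_{j=1}^4\partial_xP_r(\zeta_j).
$$
The set
$$
\cB'=\{u_r:\ r\in\cR,\ \|r\|\le B,\ \tau(r)\ge\delta\}
$$
is bounded in $\cX$ by Lemma~\ref{lem:tau}(1). We have $|\im\zeta_j|=\kappa/\sqrt2$ and
$$
\sum_j\zeta_j^{-2}=\sum_j\zeta_j^{-3}=0,\qquad\sum_j\zeta_j^{-4}=-4\kappa^{-4}.
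$$
For large $\kappa$, Lemma~\ref{lem:P} therefore yields
\begin{equation}\label{cons}
X_\kappa(r)=X(u_r)+O(\kappa^{-1}),
\end{equation}
uniformly over all $r\in\cR$ with $\|r\|\le B$ and $\tau(r)\ge\delta$.

Fix $t$ and $\kappa$, and let $r_j\to g_{t,\kappa}$ as in Lemma~\ref{lem:approx}. Then $\tau(r_j)\ge\delta$ for large $j$. By Lemma~\ref{lem:tau} we may pass to the limit in \eqref{cons}. We obtain
$$
\partial_tU_\kappa=X(U_\kappa)+O(\kappa^{-1}),\qquad|t|\le T,
$$
uniformly in $t$. Also $U_\kappa(0)=U_0$, because $\tau(1)=1$. Integrate in $t$ and let $\kappa\to\infty$. By \eqref{conv} and the continuity of $X$ on $\cX$,
$$
U(t)=U_0+\int_0^tX(U(s))\,ds .
$$
Since $T$ was arbitrary, $U$ solves \eqref{kpt} on $\R$. Differentiating the equation repeatedly shows that $U\in C^\infty(\R,\cX)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Existence has just been proved. For uniqueness, let $W=U-V$. The linear part of \eqref{kpt} has the purely imaginary symbol $i(\omega_n^3+3\sigma_n^2/\omega_n)$. The remaining term in the equation for $W$ is $-3\partial_x((U+V)W)$, which belongs to $C(I,L^2)$. We integrate the resulting equation for $|\widehat W(t,n)|^2$ in time and sum over $n$. This gives
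$$
\langle W(t)^2\rangle=-6\int_0^t\big\langle W\,\partial_x((U+V)W)\big\rangle\,ds=-3\int_0^t\big\langle W^2\,\partial_x(U+V)\big\rangle\,ds .
$$
By Gronwall's inequality, $W=0$.

It remains to prove continuity. Let $U_0^j\to U_0$ in $\cX$ and $t_j\to t$. The data form a bounded set, so one value of $\lambda$ serves for all of them, and \eqref{abound} holds uniformly. By Lemma~\ref{lem:m}, the corresponding kernels $a^j(z,w)$ converge to $a(z,w)$ in $C^\infty$ whenever $\im z\ne\im w$. This covers almost every point of $\Gamma\times\Gamma$. Moreover $g_{t_j,\infty}\to g_{t,\infty}$. By the bounds in the proof of Lemma~\ref{lem:tau} and dominated convergence, the determinants converge in $C^\infty$. Their limit is strictly positive, so the formula of Theorem~B gives $U^j(t_j)\to U(t)$ in $\cX$.
\end{proof}

\end{document}
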